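\documentclass[11pt]{amsart}

\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem*{thm*}{Theorem}

\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newtheorem{example}[equation]{Example}
\newtheorem{question}[equation]{Question}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cGL}{\mathcal{GL}}
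\newcommand{\cAut}{\mathcal{A}ut}
\newcommand{\Com}{\mathsf{Com}}
\newcommand{\Lie}{\mathsf{Lie}}
\newcommand{\one}{\mathsf{1}}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title{Simple Lie algebras and reductive groups in stable homotopy theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which split reductive groups exist over the sphere spectrum and its localizations. Such a group lifts to a differentially smooth group scheme over a connective commutative ring spectrum $R$ if and only if its bad primes, and the primes at which its centre is not smooth, are invertible in $\pi_0R$. In particular, $E_8$ has a lift over $S[1/30]$, which is unique, and has none at the primes $2$, $3$ or $5$. The group $SL_n$ has a lift precisely when $n$ is inverted.

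The exceptional groups are constructed from the spectral Lie operad, the derived Koszul dual of the commutative operad. We prove a form of Whitehead's lemmas for this operad and deduce that, away from $2$, every Lie algebra with perfect Killing form lifts uniquely to a spectral Lie algebra. The obstruction at the remaining primes is a Dyer-Lashof operation.
\end{abstract}

\maketitle

The basic example of the operadic duality of Ginzburg and Kapranov \cite{GK} relates the commutative and Lie operads. Salvatore \cite{salvatore} and Ching \cite{ching05} carried the bar construction over to topology, and Ching \cite{ching12} proved that it gives a duality for operads of spectra. The derived Koszul dual
\[ \cL := K(\Com) \]
of the commutative operad is formed by the Goodwillie derivatives of the identity functor on based spaces, and its algebras are called \emph{spectral Lie algebras}. They model unstable $v_h$-periodic homotopy theory, by a theorem of Heuts \cite{heuts}, and a variant of them governs deformation theory, by work of Brantner and Mathew \cite{BrM}. See Blans and Heuts \cite{BH} for a recent characterization of $\cL$.

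With a Lie operad over the sphere spectrum $S$ in hand, one can ask for the central objects of Lie theory. Chevalley showed that the simple Lie algebras and the reductive groups are defined over $\Z$. Are they defined over $S$?

For $GL_n$ the answer is well known. The automorphisms of a free module form a group scheme over $S$. It is not flat, but it is \emph{differentially smooth} in the sense of Lurie \cite[\S11.2]{SAG}: its cotangent complex is a vector bundle. We call a differentially smooth affine group scheme over a ring spectrum $R$ a \emph{lift} of its underlying classical group scheme over $\pi_0R$. The usual definitions of the other reductive groups involve determinants, quadratic forms or Lie brackets, and do not directly produce lifts. Our main result decides exactly when a lift exists.

\begin{thm*}
Let $G$ be a split reductive group, with character lattice $X$ and root system $\Phi$. Let $N$ be the product of the primes that are bad for $\Phi$ or divide the order of the torsion subgroup of $X/\Z\Phi$. Let $R$ be a connective $E_\infty$-ring spectrum. Then:
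\begin{itemize}
  \item $G$ has a lift over $R$ if and only if $N$ is invertible in $\pi_0R$;
  \item if $2$ is invertible and the Killing form of $G$ is perfect over $\pi_0R$, then the lift is unique up to equivalence. This holds for an almost simple group of exceptional type whenever $N$ is invertible.
\end{itemize}
\end{thm*}

For the almost simple groups, the primes to be inverted are as follows.
\[ \begin{array}{c|c|c|c}
SL_n/\mu_d & B_n, C_n \; (n \geq 2), \; D_n \; (n \geq 4) & G_2, F_4, E_6, E_7 & E_8 \\ \hline
\text{primes dividing } n/d & 2 & 2,3 & 2,3,5
\end{array} \]
So the split semisimple groups that lift to $S$ itself are the products of groups $PGL_n$.

The construction of the exceptional groups rests on a statement about operads. We regard the derived mapping space from $\cL$ to an endomorphism operad as a spectral scheme, and prove that, away from $2$, it is smooth wherever the Killing form is perfect. It follows that such Lie algebras lift uniquely to spectral Lie algebras, with smooth automorphism groups (Theorem \ref{thm:lie}). For example, there is a unique $\cL$-algebra structure on a wedge of $248$ copies of $S^1[1/30]$ that induces the bracket of $\mathfrak{e}_8$. The cohomology of all the symmetric groups contributes to the obstruction theory, so this does not follow from the classical Whitehead lemmas by degree considerations. The point is that restriction and transfer maps satisfy the relations of a Clifford algebra, and these relations are all that the classical Casimir argument uses.

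The obstruction is already present when $R$ is an Eilenberg-Mac Lane spectrum of characteristic $p$. We show that when the group scheme $\alpha_p$ acts on an $E_\infty$-algebra, a Dyer-Lashof operation can prevent a $p$-th power from being a homotopy fixed point. For each prime dividing $N$, we find a function on a centralizer in $G$ that contradicts this.

To\"en and Vezzosi \cite{TV} introduced spectral moduli of algebra structures, for the associative operad, following Rezk's study of the corresponding spaces \cite{rezk}. Our scheme of Lie structures is modelled on theirs. The lift of $PGL_n$ is implicit in the theory of Azumaya algebras \cite{AG}, and we regard the lifts of the orthogonal and symplectic groups away from $2$ as folklore. The lack of a determinant for ring spectra is also well known (see \cite{ADR}), but that excludes only one construction of $SL_n$. Devalapurkar \cite[Appendix A]{dev} studies obstructions to \emph{flat} lifts of $SL_2$, and Szafarczyk \cite{sz} studies flat lifts of schemes. That is a different problem, which we do not consider. As far as we know, the lifts of the exceptional groups and Lie algebras, their uniqueness, and the nonexistence theorem are new.

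\subsection*{Summary of the paper}

Smooth groups over ring spectra are reviewed in \S\ref{sec:smooth}. In \S\ref{sec:lie} we study maps out of the operad $\cL$ and prove the lifting theorem for Lie algebras. The existence and uniqueness parts of the main result are Theorems \ref{thm:killing} and \ref{thm:exist} of \S\ref{sec:groups}, and the nonexistence part is Theorem \ref{thm:nonexist} of \S\ref{sec:obstruction}. In \S\ref{sec:examples} we give some consequences and state two questions left open. The calculation with Dyer-Lashof operations is deferred to \S\ref{sec:proof}.

\section{Smooth groups over ring spectra} \label{sec:smooth}

We use the language of $\infty$-categories \cite{HA}. A \emph{ring} is a connective $E_\infty$-ring spectrum, algebras over a ring are also assumed connective, and ordinary commutative rings are called \emph{discrete}. Tensor products of spectra and modules are derived. We identify the affine scheme $\Spec A$ over $R$ with the functor $R' \mapsto \Map_R(A,R')$ on $R$-algebras. Its \emph{truncation} is the classical scheme $\Spec \pi_0A$, which has the same values on discrete algebras.

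\begin{definition}[Smooth schemes] \label{def:smooth}
An $R$-algebra $A$, or the scheme $\Spec A$, is \emph{smooth} if $\pi_0A$ is finitely presented over $\pi_0R$ and the cotangent complex $L_{A/R}$ is a finitely generated projective $A$-module. This is called `differentially smooth' in \cite[\S11.2.2]{SAG}. It is preserved by base change.
\end{definition}

We use the following standard facts.
\begin{enumerate}
\item[(a)] If $A$ is smooth and the differentials of $y_1,\dots,y_n \in \pi_0A$ form a basis of $\pi_0L_{A/R} = \Omega^1_{\pi_0A/\pi_0R}$, then $A$ is \'etale, and hence flat, over the free algebra $R\{y_1,\dots,y_n\}$ \cite[\S11.2.2]{SAG}. Such coordinates exist Zariski locally. In particular, the truncation of a smooth scheme is classically smooth.
\item[(b)] Every \'etale $\pi_0A$-algebra $A'_0$ is realized by a unique \'etale $A$-algebra $A'$, and $A$-algebra maps $A' \to R'$ correspond to $\pi_0A$-algebra maps $A'_0 \to \pi_0R'$ \cite[\S7.5]{HA}.
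\item[(c)] If $\cY$ is smooth, the fibres of $\cY(R) \to \cY(\pi_0R)$ are nonempty and connected. Indeed, $\tau_{\leq n}R \to \tau_{\leq n-1}R$ is a square-zero extension by $\Sigma^n\pi_nR$ \cite[\S7.4.1]{HA}, so by projectivity the map it induces on $\cY$ has nonempty $(n-1)$-connected fibres.
\end{enumerate}

\begin{definition}[Lifts] \label{def:lift}
A \emph{smooth group} over $R$ is a group object in smooth affine $R$-schemes. A \emph{lift} over $R$ of an affine group scheme $G$ over $\pi_0R$ is a smooth group $\cG$ together with an isomorphism between its truncation and $G$. An equivalence of lifts is an equivalence of groups that induces the identity on $G$.
\end{definition}

\begin{example} \label{ex:GL}
Let $V$ be a finitely generated projective $R$-module. The automorphisms of $R' \otimes_R V$ form a smooth group $\cGL(V)$. It is open in the spectrum of the free algebra on $V \otimes V^\vee$, and it lifts $GL(\pi_0V)$. We write $\cGL_n$ when $V = R^n$.
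\end{example}

There are two easy ways to make new lifts from old.

\begin{lemma} \label{lem:stabilizer}
Let a smooth group $\cH$ act on a smooth affine scheme $\cY$, and let $y \in \cY(R)$. Suppose that, on truncations, the orbit map of $y$ is surjective on tangent spaces at the identity. Then the stabilizer of $y$ is a lift of the classical stabilizer.
\end{lemma}
\begin{proof}
The stabilizer is the fibre of the orbit map, so it is affine and has the stated truncation. Since it is a group, its cotangent complex is pulled back from the identity section $e$. There it is the cofibre of $y^*L_{\cY} \to e^*L_{\cH}$, which is a split injection of finitely generated projective modules.
\end{proof}

\begin{lemma} \label{lem:etale}
Let $f: G \to H$ be an \'etale homomorphism of affine group schemes over $\pi_0R$, and let $\cH$ be a lift of $H$. Then $G$ has a lift $\cG$ with a homomorphism $\cG \to \cH$ inducing $f$, and any two such lifts are equivalent.
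\end{lemma}
\begin{proof}
The group-valued functor
\[ \cG(R') := \cH(R') \times_{H(\pi_0R')} G(\pi_0R') \]
is affine and \'etale over $\cH$ by (b). Any other such lift has a homomorphism to $\cG$ that is the identity on truncations. That homomorphism is \'etale by (a), and so is an equivalence by (b).
\end{proof}

\section{Lie structures on a projective module} \label{sec:lie}

In this section $2$ is invertible in $\pi_0R$. Operads are reduced, as in \cite{ching12}, so they are determined by their terms of arity at least $2$. We compute with operads in $H\Z[1/2]$-modules by using dg-operads; see \cite{PS} for the rectification that allows this.

We need three facts about $\cL$. First, $\cL(n)$ is a wedge of spheres of dimension $1-n$. Second,
\[ \Lie := H_*(\cL;\Z[1/2]) \]
is the shifted Lie operad, whose actions on $\Sigma\g$ are the Lie brackets on $\g$ \cite[\S9]{ching05}. Third, the homology of the bar construction on $\Lie$ is the commutative cooperad, with a copy of $\Z[1/2]$ in degree $0$ in each arity \cite{fresse}. The last is the homological form of the equivalence $K(\cL) \simeq \Com$ of \cite[\S4]{ching12}. Since $\Lie(n)$ lies in the single degree $1-n$, truncation shows that $H\Z[1/2] \otimes \cL$ is equivalent to $\Lie$ as an operad.

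\begin{definition}[Lie structures] \label{def:lie}
Let $V$ be a finitely generated projective $R$-module, and let $\cE_V$ be the reduced endomorphism operad with
\[ \cE_V(n) := \Hom_R((\Sigma V)^{\otimes n},\Sigma V), \qquad n \geq 2. \]
A \emph{Lie structure} on $V$ is an $R$-linear $\cL$-algebra structure on $\Sigma V$, that is, a map of operads $\cL \to \cE_V$. For an $R$-algebra $R'$ we set
\[ \cM_V(R') := \Map_{\mathsf{Operad}}(\cL,R' \otimes_R \cE_V). \]
The group $\cGL(V)$ acts on $\cM_V$. The stabilizer of a Lie structure $\ell$ is the functor of automorphisms of the corresponding $\cL$-algebra, which we denote by $\cAut(\ell)$.
\end{definition}

\begin{lemma} \label{lem:representable}
The functor $\cM_V$ is an affine $R$-scheme. Its truncation is the scheme of Lie brackets on $\pi_0V$.
\end{lemma}
\begin{proof}
Let $M$ be a symmetric sequence in arities $n \geq 2$ with $M(n)$ being $(1-n)$-connective. The free operad on $M$ has the same connectivity. Maps from it to $R' \otimes_R \cE_V$ are represented by the free $R$-algebra on the connective module
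\[ \bigoplus_{n \geq 2} \left(M(n) \otimes \cE_V(n)^\vee\right)_{h\Sigma_n}. \]
The operad $\cL$ is the realization of its canonical simplicial resolution by free operads of this kind. So $\cM_V$ is represented by the realization of the corresponding algebras.

If $R'$ is discrete, $R' \otimes_R \cE_V(n)$ has homotopy only in degree $1-n$. The same resolution then identifies $\cM_V(R')$ with the set of maps of graded operads from $\{\pi_{1-n}\cL(n)\}$ to $\pi_*(R' \otimes_R \cE_V)$. By the Hurewicz theorem these are the Lie brackets on $R' \otimes_R V$.
\end{proof}

The Killing form $\kappa(x,y) = \operatorname{trace}(\ad x \ad y)$ of a finitely generated projective Lie algebra $\g$ is \emph{perfect} if it identifies $\g$ with $\g^*$. This condition defines an affine open subscheme $\cM_V^\circ \subseteq \cM_V$. To prove that $\cM_V^\circ$ is smooth we need the following enlargement of the Chevalley-Eilenberg complex.

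\begin{definition}[The complexes $E^{*,q}$] \label{def:rows}
Let $\Lambda$ be a discrete $\Z[1/2]$-algebra, $\g$ a Lie algebra that is finitely generated and projective over $\Lambda$, and $M$ a discrete $\Lambda$-module. For $n,q \geq 0$ set
\[ E^{n,q} := H^q\left(\Sigma_n; \Hom_\Lambda(\g^{\otimes n},\g \otimes M) \otimes \mathrm{sgn}\right). \]
We regard $\Sigma_{n-1}$ as the subgroup of $\Sigma_n$ that fixes the first letter. For $x \in \g$ and $\xi \in \g^*$ there are three operators:
\begin{itemize}
  \item $\iota(x): E^{n,q} \to E^{n-1,q}$ restricts to $\Sigma_{n-1}$ and puts $x$ in the first variable;
  \item $\epsilon(\xi): E^{n,q} \to E^{n+1,q}$ sends $f$ to the transfer $\tr_{\Sigma_n}^{\Sigma_{n+1}}(\xi \otimes f)$;
  \item $\rho(x): E^{n,q} \to E^{n,q}$ applies $\ad x$ to the target $\g \otimes M$.
\end{itemize}
Write the identity of $\g$ as $\sum_i \xi^i \otimes x_i$ and define
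\begin{equation} \label{eq:d}
d := \sum_i \epsilon(\xi^i)\rho(x_i) - \frac{1}{2}\sum_{i,j} \epsilon(\xi^i)\epsilon(\xi^j)\iota([x_i,x_j]).
\end{equation}
For $q = 0$ this is Koszul's formula for the differential in the complex that computes $H^*(\g;\g \otimes M)$.
\end{definition}

\begin{lemma} \label{lem:whitehead}
If the Killing form of $\g$ is perfect, there is an operator $h: E^{n,q} \to E^{n-1,q}$ with $dh + hd = 1$.
\end{lemma}
\begin{proof}
The operators $\rho(x)$ commute with each $\iota(y)$ and $\epsilon(\xi)$. The transposition $(12)$ centralizes $\Sigma_{n-2}$, and inner automorphisms act trivially on the cohomology of $\Sigma_n$. Because of the sign representation, it follows that the $\iota(x)$ anticommute with each other, as do the $\epsilon(\xi)$. There are two double cosets of $\Sigma_n$ in $\Sigma_{n+1}$ for $n \geq 1$, represented by $1$ and $(12)$, and the double coset formula reads
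\[ \iota(x)\epsilon(\xi) + \epsilon(\xi)\iota(x) = \xi(x). \]
This also holds for $n = 0$.

Now we follow the classical argument \cite{CE}. Let $x^i \in \g$ correspond to $\xi^i$ under $\kappa$, and put $h := \sum_i \rho(x^i)\iota(x_i)$. The relations above give
\[ dh + hd = \sum_i \rho(x^i)\rho(x_i) + \sum_j \epsilon(\xi^j) \sum_i \Big( \rho([x_j,x^i])\iota(x_i) + \rho(x^i)\iota([x_j,x_i]) \Big). \]
The inner sum vanishes because the tensor $\sum_i x^i \otimes x_i$ is invariant. The first term is the identity because, for $y,z \in \g$,
\[ \sum_i \kappa([x^i,[x_i,y]],z) = \sum_i \kappa([z,[y,x_i]],x^i) = \kappa(y,z). \qedhere \]
\end{proof}

\begin{prop} \label{prop:smooth}
The scheme $\cM_V^\circ$ is smooth over $R$.
\end{prop}
\begin{proof}
Write $\cM_V^\circ = \Spec A$ and $\Lambda = \pi_0A$, and let $\g$ be the universal Lie algebra over $\Lambda$. By Lemma \ref{lem:representable}, $\Lambda$ is finitely presented over $\pi_0R$. So by \cite[7.2.2.6]{HA} it is enough to show that
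\[ \Ext^j_A(L_{A/R},M) = 0 \]
for $j > 0$ and every discrete $\Lambda$-module $M$. This group is the set of components of the fibre of $\cM_V(\Lambda \oplus \Sigma^jM) \to \cM_V(\Lambda)$ over $\g$. Both rings are $\Z[1/2]$-algebras, so we can compute this fibre with dg-operads.

Let $C$ be the bar construction on the aritywise tensor product of $\Lie$ with the Barratt-Eccles operad. The cobar construction on $C$ is a cofibrant replacement for $\Lie$ \cite[\S8.5]{BeM}. Each $C(n)$ is a bounded-below complex of free $\Z[1/2][\Sigma_n]$-modules, and $H_*C$ is the commutative cooperad. In particular $C(n)$ is chain homotopy equivalent to a projective resolution of the trivial module.

Let $\cE = \Lambda \otimes_R \cE_V$. The bracket of $\g$ determines a twisting morphism $\tau: C \to \cE$. The lifts of $\tau$ to $\cE \oplus \Sigma^j(\cE \otimes M)$ are the cycles of degree $-1-j$ in the complex
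\[ \prod_{n \geq 2} \Hom_{\Sigma_n}(C(n),\cE(n) \otimes M), \qquad f \mapsto \partial f + [\tau,f]. \]
Here $[-,-]$ is the convolution bracket, defined by decomposing in $C$ along trees with two vertices and composing in $\cE$. Using the path object given by the cochains on an interval, we see that two lifts are homotopic over $\cE$ exactly when they differ by a boundary.

Filter this complex by arity. The operator $[\tau,-]$ raises arity, so the first page of the spectral sequence consists of the groups $E^{n,q}$ with $n \geq 2$, and $E^{n,q}$ contributes to $\Ext^{n+q-2}$. The filtration is complete and there are finitely many terms in each degree, so the spectral sequence converges.

We claim that $d_1$ is, up to sign, the operator \eqref{eq:d}. Only the binary part of $\tau$ contributes to $d_1$, and this is the augmentation of $C(2)$ followed by the bracket. There are two shapes of tree, according as the binary vertex is the lower or the upper one. After augmenting $C(2)$, the corresponding decompositions are maps
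\[ C(n+1) \to \operatorname{Ind}_{\Sigma_n}^{\Sigma_{n+1}} C(n), \qquad C(n+1) \to \operatorname{Ind}_{\Sigma_2 \times \Sigma_{n-1}}^{\Sigma_{n+1}} C(n). \]
They are determined up to homotopy by their effect on $H_0$. There they send the generator to the sum of all cosets, so they induce the transfers. Hence
\[ \pm d_1f = \tr_{\Sigma_n}^{\Sigma_{n+1}}\big([y_0,f(y_1,\dots,y_n)]\big) - \tr_{\Sigma_2 \times \Sigma_{n-1}}^{\Sigma_{n+1}}\big(f([y_0,y_1],y_2,\dots,y_n)\big), \]
where the expressions in parentheses indicate the maps on coefficients. The relative sign is the familiar one for $q = 0$. It does not depend on $q$, because the factor $(-1)^q$ in the graded commutator cancels the one from moving $\tau$ past $C(n)_q$. Finally, a transfer from $\Sigma_2 \times \Sigma_{n-1}$ is half the transfer of the restriction to $\Sigma_{n-1}$. This gives \eqref{eq:d}.

For $q > 0$ we have $E^{0,q} = E^{1,q} = 0$, so Lemma \ref{lem:whitehead} shows that the $q$-th row of the spectral sequence is exact. For $q = 0$ it shows that the row is exact except at $n = 2$. That term contributes only to $\Ext^0$.
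\end{proof}

\begin{theorem} \label{thm:lie}
Let $R$ be a ring in which $2$ is invertible, and $\g$ a finitely generated projective Lie algebra over $\pi_0R$ with perfect Killing form. Let $V$ be the projective $R$-module with $\pi_0V = \g$. Then:
\begin{enumerate}
  \item the space of Lie structures on $V$ that induce the given bracket is nonempty and connected;
  \item for such a structure $\ell$, the group $\cAut(\ell)$ is a lift of $\Aut(\g)$, and $\ad$ identifies $\g$ with the Lie algebra of $\Aut(\g)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The first part follows from Proposition \ref{prop:smooth} and fact (c). The tangent space at $\g$ to the scheme of Lie brackets is the module of cocycles in $E^{2,0}$, taking $M = \pi_0R$. The derivative of the orbit map is, up to sign, $d: \End(\g) = E^{1,0} \to E^{2,0}$. By Lemma \ref{lem:whitehead} its image is the module of cocycles, and $\ad$ is an isomorphism from $\g$ to its kernel. The second part now follows from Lemma \ref{lem:stabilizer}.
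\end{proof}

\section{Lifting reductive groups} \label{sec:groups}

We first show that every smooth group has a spectral Lie algebra. In characteristic zero this construction appears in Gaitsgory and Rozenblyum \cite[Chapter 7]{GR}.

\begin{definition}[The Lie structure of a smooth group] \label{def:tangent}
Let $A$ be an augmented $R$-algebra with augmentation ideal $I$. Its cotangent space $R \otimes_A L_{A/R}$ is the bar construction $Q(A) := B(\one,\Com,I)$ \cite{basterra}. This is a coalgebra over the cooperad $B\Com$ \cite[\S7]{ching05}, so its $R$-linear dual, the tangent space, is an $\cL$-algebra.

Let $\cG$ be a smooth group with tangent space $V$ at the identity. Taking tangent spaces in the nerve $\cG^\bullet$ gives a simplicial $\cL$-algebra whose underlying simplicial module is the nerve of $V$. Its realization is $\Sigma V$, so we obtain a Lie structure $\ell_{\cG}$ on $V$. The construction is functorial and commutes with base change. The conjugation action of $\cG$ on itself therefore gives a homomorphism
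\[ \Ad: \cG \to \cAut(\ell_{\cG}) \]
which on truncations is the classical adjoint representation.
\end{definition}

\begin{lemma} \label{lem:bracket}
If $2$ is invertible, then $\ell_{\cG}$ induces the classical bracket on $\g = \pi_0V$, up to a sign independent of $\cG$.
\end{lemma}
\begin{proof}
The cofibre sequence of right $\Com$-modules $\Com_{=2} \to \Com_{\leq 2} \to \one$ gives a cofibre sequence
\begin{equation} \label{eq:second-order}
(Q \otimes Q)_{h\Sigma_2} \to B(\Com_{\leq 2},\Com,I) \to Q,
\end{equation}
where $Q = Q(A)$. Up to sign, the binary cooperation $Q \to \Sigma Q \otimes Q$ is the connecting map of this sequence followed by the transfer. To see this, note that both are induced by maps of right $\Com$-modules from $\one$ to the trivial module $S^1 \wedge (\Sigma_2)_+$ in arity $2$. Such a map corresponds to an equivariant map $B\Com(2) = S^1 \to S^1 \wedge (\Sigma_2)_+$, and so to an integer. For the cooperation the integer is $\pm 1$ by the counit axiom. For the connecting map it is $\pm 1$ because $B(\Com_{\leq 2},\Com,\one)(2)$ is contractible.

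By base change we can assume $R$ is discrete. For smooth $A$, with $\m = \pi_0I$, the terms of \eqref{eq:second-order} are then discrete, and the sequence is
\[ 0 \to \Sym^2(\m/\m^2) \to \m/\m^3 \to \m/\m^2 \to 0. \]
Apply this to the nerve of $\cG$. Let $f$ be a function on the truncation of $\cG$ that vanishes at the identity. Up to sign, the connecting map sends $df \in \g^*$ to the class of $f(xy) - f(x) - f(y)$, which is a bilinear form $\beta_f$ on $\g$. The transfer followed by the shuffle map sends this to $\beta_f(x,y) - \beta_f(y,x) = df([x,y])$.
\end{proof}

\begin{theorem} \label{thm:killing}
Let $R$ be a ring in which $2$ is invertible, and $G$ a smooth affine group scheme over $\pi_0R$ whose Lie algebra $\g$ has perfect Killing form. Then $G$ has a lift over $R$, and any two lifts are equivalent.
\end{theorem}
\begin{proof}
By Theorem \ref{thm:lie}, $\Aut(\g)$ has a lift, and $\Ad: G \to \Aut(\g)$ is a homomorphism of smooth groups that is an isomorphism on Lie algebras. So $\Ad$ is \'etale, and Lemma \ref{lem:etale} gives a lift of $G$.

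Let $\cG$ and $\cG'$ be two lifts. By Lemma \ref{lem:bracket} and Theorem \ref{thm:lie}(1), there is an equivalence between the $\cL$-algebras given by $\ell_{\cG}$ and $\ell_{\cG'}$ that induces the identity on $\g$. So both $\cG$ and $\cG'$ have homomorphisms to $\cAut(\ell_{\cG})$ inducing $\Ad$. They are equivalent by Lemma \ref{lem:etale}.
\end{proof}

Recall that the \emph{bad primes} of an irreducible root system are $2$ for every type other than $A$, together with $3$ for the exceptional types and $5$ for $E_8$. A prime is bad for $\Phi$ if it is bad for some component.

\begin{cor} \label{cor:exceptional}
A split almost simple group of exceptional type has a unique lift over any ring in which its bad primes are invertible.
\end{cor}
\begin{proof}
The Cartan matrices of $G_2, F_4, E_6, E_7, E_8$ have determinants $1,1,3,2,1$. These are invertible, so the Lie algebra has a Chevalley basis formed by the root vectors $e_\alpha$ and the simple coroots $h_\alpha$. Invariance of $\kappa$ gives $\kappa(h_\alpha,h) = \kappa(e_\alpha,e_{-\alpha})\alpha(h)$ for $h$ in the Cartan subalgebra. So $\kappa$ is perfect provided that each $\kappa(h_\alpha,h_\alpha) = \sum_{\beta \in \Phi} \beta(h_\alpha)^2$ is invertible. These numbers are $16$ and $48$ for $G_2$, they are $36$ and $72$ for $F_4$, and they are $48$, $72$, $120$ for $E_6$, $E_7$, $E_8$.
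\end{proof}

The Killing form of a classical group can degenerate at good primes, so we treat these groups directly. We form quotients in \'etale sheaves, using the following observation. If a group stack $B\mathcal{Z}$ acts on $B\cK$, then looping the bar construction of the action gives a simplicial group. Its realization is the quotient $\cK/\mathcal{Z}$, which is therefore a group.

\begin{lemma} \label{lem:typeA}
Let $\chi: \Gm^r \to \Gm^s$ be a homomorphism, and embed $\Gm^r$ in $\prod_{i=1}^r GL_{n_i} \times \Gm^s$ by scalar matrices and $\chi$. Then the quotient group has a lift over $S$.
\end{lemma}
\begin{proof}
Tensor product makes $B\cGL_1$ an $E_\infty$-group that acts on $B\cGL_n$. The integer matrix $\chi$ determines a map of $E_\infty$-groups $B\cGL_1^r \to B\cGL_1^s$. Putting $\cK = \prod_i \cGL_{n_i} \times \cGL_1^s$, we get a group $\cK/\cGL_1^r$.

Choose one entry in each of the $r$ matrices. The open subscheme of $\cK$ where these entries are invertible maps equivariantly to $\cGL_1^r$. Its quotient is thus the locus where the chosen entries equal $1$, which is open in the spectrum of a free algebra on degree $0$ generators. These open subschemes cover $\cK$. So $\cK/\cGL_1^r$ is a smooth spectral scheme whose truncation is the classical quotient. A spectral scheme with affine truncation is affine \cite[\S1.1.6]{SAG}.
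\end{proof}

\begin{lemma} \label{lem:BCD}
The split adjoint groups of types $B$, $C$ and $D$ have lifts over $S[1/2]$.
\end{lemma}
\begin{proof}
Let $R = S[1/2]$. A symmetric or skew form on $V$ is a $\Sigma_2$-equivariant map $V \otimes V \to R$, where $\Sigma_2$ acts on $R$ trivially or by the sign. Since $2$ is invertible, the forms on $R^n$ are represented by the free algebra on a projective module. The orbit map of a perfect form $J$ has derivative $a \mapsto a^tJ + Ja$, which is surjective. Lemma \ref{lem:stabilizer} gives lifts $\mathcal{O}_n$ and $\mathcal{S}p_{n}$ of the split orthogonal and symplectic groups.

Let $\cK = \Spec A$ be one of these lifts. Tensor product of forms gives an action of $B\mathcal{O}_1$ on $B\cK$. The group $\mathcal{O}_1$ is \'etale, so it is the constant group $\{\pm 1\}$, and it acts freely on $\Spec \pi_0A$. By Galois descent on homotopy groups, $A^{h\{\pm 1\}} \to A$ is a finite \'etale Galois extension. So $\cK/\{\pm 1\} = \Spec A^{h\{\pm 1\}}$ is a smooth group. Each of the required adjoint groups is an open subgroup of $O_n/\{\pm 1\}$ or $Sp_n/\{\pm 1\}$, and we apply Lemma \ref{lem:etale}.
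\end{proof}

\begin{theorem} \label{thm:exist}
Let $G$ be a split reductive group and let $N$ be as in the introduction. Then $G$ has a lift over $S[1/N]$, and hence over every ring in which $N$ is invertible.
\end{theorem}
\begin{proof}
We work over $\Z[1/N]$. Write the simply connected cover of the derived group of $G$ as $\prod_{i=1}^r SL_{n_i} \times G'$, where $G'$ has no factor of type $A$. Only bad primes divide the order of the centre $Z'$ of $G'$.

The centre $Z$ of $G$ has character group $X/\Z\Phi$. The subgroup $Z[N^a]$ is finite \'etale. For large $a$ it contains the image of $Z'$, and $Z/Z[N^a]$ is a split torus. By Lemma \ref{lem:etale} we can replace $G$ with $G/Z[N^a]$. So assume that $Z = \Gm^s$ and that $Z'$ maps trivially to $G$. Then
\[ G \cong G'/Z' \times \Big( \prod_i SL_{n_i} \times Z \Big) \Big/ \prod_i \mu_{n_i} \]
for some homomorphism $\prod_i \mu_{n_i} \to Z$. This extends to $\chi: \Gm^r \to Z$ because the character group of $Z$ is free. The second factor of $G$ is then the group of Lemma \ref{lem:typeA}. The first is a product of groups covered by Corollary \ref{cor:exceptional} and Lemma \ref{lem:BCD}.
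\end{proof}

\section{An obstruction at the remaining primes} \label{sec:obstruction}

In this section $k$ is an algebraically closed field of characteristic $p$, regarded as a discrete ring. A classical smooth $k$-scheme of positive dimension is not smooth in the sense of Definition \ref{def:smooth}, since free $k$-algebras have higher homotopy groups. So the lifting problem is not trivial even over $k$.

\begin{definition}[Norms] \label{def:norm}
Let $\alpha_p$ be the kernel of Frobenius on the additive group. A representation of $\alpha_p$ is a module over $k[\theta]/\theta^p$, with $\theta$ acting on tensor products by the Leibniz rule. We call the elements of $\ker\theta$ \emph{invariants} and the elements of the image of $\theta^{p-1}$ \emph{norms}. In an algebra with $\alpha_p$-action, $p$-th powers are invariant, and the norms form an ideal in the ring of invariants.
\end{definition}

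Our obstruction is the following. It is proved in \S\ref{sec:proof}.

\begin{prop} \label{prop:key}
Let $\alpha_p$ act on a smooth affine scheme $\Spec A$ over $k$, and let $\m \subset \pi_0A$ be a maximal ideal with $\theta\m \subseteq \m$. Let $\mathcal{O}$ be the local ring of $\pi_0A$ at $\m$. If $\psi \in \m\mathcal{O}$ and $\psi^p$ is a norm in $\mathcal{O}$, then $\theta^{p-1}\psi \in \m^2\mathcal{O}$.
\end{prop}

\begin{example} \label{ex:SL2}
Let $p = 2$, and let $\alpha_2$ act on $SL_2$ by conjugation with upper unitriangular matrices. Then $\theta g_{11} = g_{21}$ and $\theta g_{12} = g_{11} + g_{22}$, so
\[ \theta(g_{11}g_{12}) = g_{11}^2 + \det g = (g_{11} + 1)^2. \]
But $\theta(g_{11} + 1) = g_{21}$ has nonzero differential at the identity. So $SL_2$ has no lift over $k$.
\end{example}

To generalize this example we need one lemma on invariants and one on root systems. Let $J$ be the upper triangular nilpotent Jordan block of size $p$. Since $J^p = 0$, there is a homomorphism $\alpha_p \to SL_p$ given by $s \mapsto \sum_{i<p} s^iJ^i/i!$. We let $\alpha_p$ act on $p \times p$ matrices by conjugation.

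\begin{lemma} \label{lem:det}
The function $\det(g)/g_{11}^p - 1$ is a norm on the open subset $g_{11} \neq 0$ of $PGL_p$.
\end{lemma}
\begin{proof}
We first describe some symmetric powers, as in \cite{AF}. Over $k[\theta]/\theta^p$, free, projective and injective modules coincide, and the tensor product of a free module with any module is free. Let $V_n = k[\theta]/\theta^n$, with generator $c$, for $1 \leq n \leq p$. Multiplication by $\theta^{n-1}c$ gives exact sequences
\[ 0 \to \Sym^{d-1}V_n \to \Sym^dV_n \to \Sym^dV_{n-1} \to 0. \]
For $0 < d < p$ the module $\Sym^dV_p$ is a summand of $V_p^{\otimes d}$, so is free. By descending induction on $n$, it follows that $\Sym^dV_n$ is free when $d < p < n+d$. The kernel of $\Sym^pV_p \to \Sym^pV_1$ is an iterated extension of the modules $\Sym^{p-1}V_n$ for $2 \leq n \leq p$. So $\Sym^pV_p$ is the sum of $k \cdot c^p$ and a free module.

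The module $W$ of linear forms on matrices is isomorphic to $V_p \otimes V_p^*$, so it is free, say on $c_1,\dots,c_p$. Expanding the symmetric power of a direct sum, we see that $\Sym^pW$ is the sum of a free module and the span of the $c_i^p$. Invariants in a free module are norms, so
\[ \det(g) - g_{11}^p = \theta^{p-1}u + \sum_i a_ic_i^p \]
for some $u \in \Sym^pW$ and $a_i \in k$. Now restrict to the matrices that commute with $J$. These are triangular with constant diagonal, so the left side vanishes on them. So does $\theta^{p-1}u$. The $c_i$ restrict to coordinates on this space, since its dual is $W/\theta W$. Hence each $a_i$ is zero, and our function is $\theta^{p-1}(u/g_{11}^p)$.
\end{proof}

\begin{lemma} \label{lem:roots}
If $p$ divides $N$, there is a subsystem $\Psi = \Phi \cap \Z\Psi$ of $\Phi$, all of whose components have type $A_{p-1}$, such that $X/\Z\Psi$ has $p$-torsion.
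\end{lemma}
\begin{proof}
First we find a subset $\Psi$ for which $X/\Z\Psi$ has $p$-torsion. If $X/\Z\Phi$ has $p$-torsion, we take $\Phi$. If $p$ is bad, it is the coefficient of a simple root in the highest root of some component. We then take that highest root together with all the other simple roots.

Among the subsets with this property that satisfy $\Psi = \Phi \cap \Z\Psi$, choose a minimal one, and let $\Delta$ be a base of it. Choose $\lambda \in X \setminus \Z\Psi$ with $p\lambda = \sum_{\alpha \in \Delta} a_\alpha\alpha$ for integers $a_\alpha$. If $p$ divided some $a_\beta$, then $\lambda - (a_\beta/p)\beta$ would have order $p$ modulo the span of $\Delta \setminus \{\beta\}$, contradicting minimality. So no $a_\alpha$ is divisible by $p$, whereas
\[ \sum_{\alpha \in \Delta} a_\alpha\langle\alpha,\beta^\vee\rangle \equiv 0 \pmod{p} \qquad \text{for all } \beta \in \Delta. \]

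Suppose $p = 2$. A connected Dynkin diagram with more than one node has an end node $\beta$ whose neighbour $\alpha$ satisfies $\langle\alpha,\beta^\vee\rangle = -1$. Then $a_\alpha$ would be even. So each component has type $A_1$.

Suppose $p$ is odd. The Cartan determinant of each component is divisible by $p$. So the component has type $A_{n-1}$ with $p \mid n$, or type $E_6$ with $p = 3$. Moving inward from an end node, up to the first branch node, the coefficients are congruent to $a, 2a, 3a, \dots$. The $p$-th of these is zero modulo $p$, which excludes $E_6$ and $n > p$.
\end{proof}

\begin{theorem} \label{thm:nonexist}
If a split reductive group $G$ has a lift over $R$, then $N$ is invertible in $\pi_0R$.
\end{theorem}
\begin{proof}
Otherwise, base change gives a lift $\cG = \Spec A$ over an algebraically closed field $k$ whose characteristic $p$ divides $N$. Over a field, derived and classical products of schemes agree, so the inclusion of the truncation $G \to \cG$ is a homomorphism. Thus $G$ acts on $\cG$ by conjugation.

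The first step is to pass to a centralizer. Take $\Psi$ as in Lemma \ref{lem:roots}, with $m$ components. Let $D$ be the subgroup scheme of the maximal torus $T$ with character group $X/\Z\Psi$. The centralizer $C_G(D)$ is smooth, and its identity component $H$ is reductive with root system $\Psi$ \cite[A.8.10, A.8.12]{CGP}. The simply connected cover of its derived group and its adjoint quotient give homomorphisms
\[ SL_p^m \to H \to PGL_p^m, \]
which we choose compatibly with $T$ and the diagonal tori. Map $\alpha_p$ to $H$ by using $J$ in every factor of $SL_p^m$.

The action of $D$ is a grading of $A$ by $X/\Z\Psi$. Let $A \mapsto A_D$ be left adjoint to the functor that places an algebra in grading $0$. Mapping to discrete algebras shows that $\Spec A_D$ has truncation $C_G(D)$. Mapping to square-zero extensions shows that $L_{A_D/k}$ is the summand of $A_D \otimes_A L_{A/k}$ in grading $0$. So $A_D$ is smooth. The construction commutes with base change and $\alpha_p$ commutes with $D$, so $\alpha_p$ acts on $\Spec A_D$. Proposition \ref{prop:key} therefore applies to the local ring of $H$ at the identity.

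The second step is to choose a function. Let $\lambda \in X$ have order $p$ modulo $\Z\Psi$. Then $\lambda$ lies in the weight lattice of $\Psi$. Changing it by an element of $\Z\Psi$, and reordering the components, we can assume that
\[ \lambda = \sum_{j=1}^m b_j\omega_j, \qquad 0 \leq b_j < p, \quad b_1 \neq 0, \]
where $\omega_j$ is the first fundamental weight of the $j$-th component. On the big cell $U^-TU^+$ of $H$ define
\[ \psi(u^-tu^+) := \lambda(t)^{-1} - 1. \]
Let $f_j$ be the function of Lemma \ref{lem:det}, pulled back from the $j$-th factor of $PGL_p^m$. The first entry of a matrix $u^-tu^+$ is $t_1$, and $p\omega_j$ is the character $t_1^p/(t_1 \cdots t_p)$ of that factor. So
\[ \psi^p = \prod_j (1 + f_j)^{b_j} - 1. \]
This is a norm, because the $f_j$ are norms and norms form an ideal in the invariants.

The last step is to compute the differential of $\theta^{p-1}\psi$ at the identity. Up to sign it is $d\psi \circ (\ad J)^{p-1}$. We evaluate it on the matrix unit $E_{p1}$ in the first copy of $\mathfrak{sl}_p$. In characteristic $p$,
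\[ (\ad J)^{p-1}E_{p1} = \sum_{i=0}^{p-1} J^iE_{p1}J^{p-1-i} \]
is the identity matrix. On the torus of this copy of $SL_p$ we have $\lambda(t) = t_1^{b_1}$, so $d\psi$ takes the value $-b_1 \neq 0$ on the identity matrix. This contradicts Proposition \ref{prop:key}.
\end{proof}

This completes the proof of the main theorem, given Proposition \ref{prop:key}.

\section{Examples and questions} \label{sec:examples}

\begin{example}
Theorem \ref{thm:lie} gives spectral Lie algebras $\g_2$, $\mathfrak{f}_4$, $\mathfrak{e}_6$, $\mathfrak{e}_7$ over $S[1/6]$ and $\mathfrak{e}_8$ over $S[1/30]$. Heuts \cite{heuts} identifies $v_h$-periodic spaces with $T(h)$-local spectral Lie algebras. So for each $p \geq 7$ and $h \geq 1$, the Lie algebra $\mathfrak{e}_8$ determines a $v_h$-periodic space whose Bousfield-Kuhn spectrum is a sum of $248$ copies of $\Sigma L_{T(h)}S$.
\end{example}

The main theorem also locates precisely the failure of the determinant.

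\begin{cor} \label{cor:det}
There is a homomorphism $\cGL_n \to \cGL_1$ over $R$ that induces the determinant if and only if $n!$ is invertible in $\pi_0R$.
\end{cor}
\begin{proof}
If $n!$ is invertible, the functor $V \mapsto \Sigma^{-n}((\Sigma V)^{\otimes n})_{h\Sigma_n}$ takes projective modules of rank $n$ to projective modules of rank $1$, and gives such a homomorphism. Conversely, given a homomorphism and a prime $p \leq n$, restrict it to $\cGL_p$. The kernel is a lift of $SL_p$ by Lemma \ref{lem:stabilizer}, so $p$ is invertible by Theorem \ref{thm:nonexist}.
\end{proof}

\begin{example}
Lifts are not always unique. Over $\Z[1/3]$ the homomorphism $GL_3 \to PGL_3 \times \Gm$, given by the projection and the determinant, is \'etale. Lemma \ref{lem:etale} gives a lift of $GL_3$ over $S[1/3]$ on which the determinant is defined. By Corollary \ref{cor:det} it is not equivalent to $\cGL_3$.
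\end{example}

\begin{question}
How many lifts does a classical group have at a prime that does not divide $N$, but at which its Killing form degenerates?
\end{question}

\begin{question}
Do the exceptional Lie algebras admit Lie structures over $S_{(p)}$ at their bad primes? Theorem \ref{thm:nonexist} does not decide this, since the automorphism group of a Lie structure need not be smooth.
\end{question}

\section{Proof of Proposition \ref{prop:key}} \label{sec:proof}

The proof computes one differential in a homotopy fixed point spectral sequence for $\alpha_p$. It is in the spirit of Kudo's transgression theorem. Put $r := 2p-3$. The group $H_i(\Sigma_p;k)$ is zero for $0 < i < r$ and one-dimensional for $i = r$.

\begin{definition}[The first Dyer-Lashof operation] \label{def:q}
Fix a generator of $H_r(\Sigma_p;k)$. For a $k$-algebra $A$ and $y \in \pi_0A$, let $q(y) \in \pi_rA$ be the image of this generator under the map
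\[ (k^{\otimes p})_{h\Sigma_p} \to (A^{\otimes p})_{h\Sigma_p} \to A \]
determined by $y$. Up to a unit, $q$ is $\beta Q^1$ for odd $p$ and $Q^1$ for $p = 2$.
\end{definition}

The free algebra $k\{y_1,\dots,y_n\}$ has no homotopy in degrees $0 < i < r$, and $\pi_r$ is free over $\pi_0 = k[y_1,\dots,y_n]$ on the classes $q(y_i)$ \cite[I.4]{CLM}. Now let $A$ and $\m$ be as in Proposition \ref{prop:key}. By fact (a) of \S\ref{sec:smooth}, $\pi_iA = 0$ for $0 < i < r$. Moreover:
\begin{equation} \label{eq:basis}
\text{if $y_1,\dots,y_n \in \m$ give a basis of $\m/\m^2$, then the $q(y_i)$ give a basis of $\pi_rA/\m\pi_rA$.}
\end{equation}

The action of $\alpha_p$ makes $A$ a commutative algebra in the derived $\infty$-category of $k[\theta]/\theta^p$-modules, with tensor product over $k$. All $\Ext$ groups below are taken in this category, or in its graded version.

\begin{definition}[The obstruction class] \label{def:o}
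Let $Y$ be a connective object with $\pi_iY = 0$ for $0 < i < r$, and let $y \in \pi_0Y$ be invariant. Define
\[ o(y) \in \Ext^{r+1}(k,\pi_rY) \]
to be the composite of $y: k \to \pi_0Y$ with the Postnikov invariant $\pi_0Y \to \Sigma^{r+1}\pi_rY$. This class is natural in $Y$, and it vanishes exactly when $y$ lifts to a map $k \to \tau_{\leq r}Y$.
\end{definition}

Let $F$ be the free module with basis $c_j = \theta^jc_0$ for $0 \leq j < p$. Any $w \in \pi_0Y$ is represented by a map $F \to Y$, and composing with $c_{p-1}: k \to F$ gives a lift of $\theta^{p-1}w$. Thus $o$ vanishes on norms.

The universal $p$-th power lives in
\[ U := (F^{\otimes p})_{h\Sigma_p}. \]
The group $\Sigma_p$ permutes the standard basis of $F^{\otimes p}$, and the stabilizers have order prime to $p$ except at the tensors $c_j^{\otimes p}$. So $\pi_0U = \Sym^pF$, and for $i > 0$,
\begin{equation} \label{eq:U}
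\pi_iU = \bigoplus_{j=0}^{p-1} H_i(\Sigma_p;k) \cdot c_j^{\otimes p}.
\end{equation}
We write $q(c_j)$ for the resulting basis of $\pi_rU$.

\begin{lemma} \label{lem:kudo}
The operator $\theta$ is zero on $\pi_rU$, and
\[ o(c_0^p) = \gamma \otimes q(c_{p-1}) \]
for a nonzero class $\gamma \in \Ext^{2p-2}(k,k)$.
\end{lemma}
\begin{proof}
Give $\theta$ weight $1$ and $c_j$ weight $j$, and work with graded modules. By \eqref{eq:U}, the groups $\pi_iU$ for $i > 0$ lie in weights $0,p,\dots,p(p-1)$. So $\theta$ acts on them by zero.

The minimal free resolution of $k$ has differentials alternately $\theta$ and $\theta^{p-1}$. Its generator in degree $2a$ has weight $pa$, and its generator in degree $2a+1$ has weight $pa+1$. In the graded category, $\Ext^{r+1}(k,\pi_rU)$ is therefore the part of $\pi_rU$ of weight $p(p-1)$, which is spanned by $q(c_{p-1})$. In the same way, $\Ext^{i+1}(k,\pi_iU) = 0$ for all $i > r$. So $o(c_0^p)$ has the stated form. If $\gamma$ were zero, $c_0^p$ would lift through the whole Postnikov tower and give a nonzero graded map $k \to U$.

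We claim, however, that the graded mapping complex $\RHom(k,U)$ is zero. On objects concentrated in weights at most $p(p-1)$, the functor $\RHom(k,-)$ is computed by finitely many terms of the resolution. It therefore commutes with colimits of such objects, and
\[ \RHom(k,U) \simeq \RHom(k,F^{\otimes p})_{h\Sigma_p}. \]
The module $F^{\otimes p}$ is free, and hence injective. Its weight $0$ part is spanned by $c_0^{\otimes p}$, which is not invariant. So $\RHom(k,F^{\otimes p}) = 0$, and $\gamma \neq 0$. The minimal resolution also shows that $\gamma$ remains nonzero when we forget the grading.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key}]
Suppose that $\psi^p = \theta^{p-1}w$. For $v \in \pi_0A \setminus \m$ we have $(v\psi)^p = \theta^{p-1}(v^pw)$. Since $\theta$ preserves $\m$ and $\m^2$, replacing $\psi$ with $v\psi$ multiplies the class of $\theta^{p-1}\psi$ in $\m/\m^2$ by a nonzero scalar. So we can clear denominators and assume that $\psi \in \m$ and that $\psi^p$ is a norm in $\pi_0A$. Then $o(\psi^p) = 0$.

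Each $y \in \pi_0A$ determines an equivariant map $F \to A$, and hence an equivariant map $U \to A$. The latter sends $c_0^p$ to $y^p$ and $q(c_j)$ to $q(\theta^jy)$. By Lemma \ref{lem:kudo}, each $q(y)$ is invariant. So by \eqref{eq:basis}, $\theta$ acts by zero on the quotient module $\pi_rA/\m\pi_rA$.

Taking $y = \psi$, we find that the image of $o(\psi^p)$ in
\[ \Ext^{2p-2}(k,\pi_rA/\m\pi_rA) \cong \Ext^{2p-2}(k,k) \otimes_k \pi_rA/\m\pi_rA \]
is $\gamma \otimes q(\theta^{p-1}\psi)$. As $\gamma \neq 0$, it follows that $q(\theta^{p-1}\psi) \in \m\pi_rA$. By \eqref{eq:basis}, the element $\theta^{p-1}\psi$ of $\m$ cannot be part of a basis of $\m/\m^2$. So it lies in $\m^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AF} G. Almkvist and R. Fossum, \emph{Decomposition of exterior and symmetric powers of indecomposable $\Z/p\Z$-modules in characteristic $p$ and relations to invariants}, Lecture Notes in Math. 641, Springer, 1978.

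\bibitem{AG} B. Antieau and D. Gepner, \emph{Brauer groups and \'etale cohomology in derived algebraic geometry}, Geom. Topol. \textbf{18} (2014).

\bibitem{ADR} C. Ausoni, B. I. Dundas and J. Rognes, \emph{Divisibility of the Dirac magnetic monopole as a two-vector bundle over the three-sphere}, Doc. Math. \textbf{13} (2008).

\bibitem{basterra} M. Basterra, \emph{Andr\'e-Quillen cohomology of commutative $S$-algebras}, J. Pure Appl. Algebra \textbf{144} (1999).

\bibitem{BeM} C. Berger and I. Moerdijk, \emph{The Boardman-Vogt resolution of operads in monoidal model categories}, Topology \textbf{45} (2006).

\bibitem{BH} M. Blans and G. Heuts, \emph{A characterization of the spectral Lie operad}, arXiv:2606.17313.

\bibitem{BrM} L. Brantner and A. Mathew, \emph{Deformation theory and partition Lie algebras}, arXiv:1904.07352.

\bibitem{CE} C. Chevalley and S. Eilenberg, \emph{Cohomology theory of Lie groups and Lie algebras}, Trans. Amer. Math. Soc. \textbf{63} (1948).

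\bibitem{ching05} M. Ching, \emph{Bar constructions for topological operads and the Goodwillie derivatives of the identity}, Geom. Topol. \textbf{9} (2005).

\bibitem{ching12} M. Ching, \emph{Bar-cobar duality for operads in stable homotopy theory}, J. Topol. \textbf{5} (2012), arXiv:1009.5034.

\bibitem{CLM} F. R. Cohen, T. J. Lada and J. P. May, \emph{The homology of iterated loop spaces}, Lecture Notes in Math. 533, Springer, 1976.

\bibitem{CGP} B. Conrad, O. Gabber and G. Prasad, \emph{Pseudo-reductive groups}, second ed., Cambridge Univ. Press, 2015.

\bibitem{dev} S. K. Devalapurkar, \emph{Chromatic aberrations of geometric Satake over the regular locus}, arXiv:2303.09432.

\bibitem{fresse} B. Fresse, \emph{Koszul duality of operads and homology of partition posets}, Contemp. Math. \textbf{346} (2004).

\bibitem{GR} D. Gaitsgory and N. Rozenblyum, \emph{A study in derived algebraic geometry, Volume II}, Amer. Math. Soc., 2017.

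\bibitem{GK} V. Ginzburg and M. Kapranov, \emph{Koszul duality for operads}, Duke Math. J. \textbf{76} (1994).

\bibitem{heuts} G. Heuts, \emph{Lie algebras and $v_n$-periodic spaces}, Ann. of Math. \textbf{193} (2021).

\bibitem{HA} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{SAG} J. Lurie, \emph{Spectral algebraic geometry}, 2018.

\bibitem{PS} D. Pavlov and J. Scholbach, \emph{Admissibility and rectification of colored symmetric operads}, J. Topol. \textbf{11} (2018).

\bibitem{rezk} C. Rezk, \emph{Spaces of algebra structures and cohomology of operads}, Ph.D. thesis, MIT, 1996.

\bibitem{salvatore} P. Salvatore, \emph{Configuration operads, minimal models and rigidity}, D.Phil. thesis, Oxford, 1998.

\bibitem{sz} R. Szafarczyk, \emph{An obstruction to lifting schemes to spectral schemes}, arXiv:2607.11853.

\bibitem{TV} B. To\"en and G. Vezzosi, \emph{Brave new algebraic geometry and global derived moduli spaces of ring spectra}, arXiv:math/0309145.

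\end{thebibliography}

\end{document}
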